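\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Curves not dominated by smooth plane curves]
{On curves over number fields which are not dominated
by smooth plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
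We show that a curve of genus $g$ which is the image of a smooth plane
curve satisfies $\lambda_1\cdot\mathrm{Area}\le 44\pi\sqrt{g+1}$ for every
conformal metric, whatever the degrees of the plane curve and of the map.
It follows that not every curve over $\overline{\QQ}$ is dominated by a
smooth plane curve: no modular curve of genus greater than $2110$ is.
We obtain similar results for plane curves with few singularities and
for smooth complete intersections in a fixed projective space.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g\ge2$.
We say that an integral curve $X$ \emph{dominates} $C$ if there is a
non-constant morphism from the normalization of $X$ to $C$.
Few curves are isomorphic to smooth plane curves, but many more are
dominated by them. For example, if $f$ is a binary form of degree $2g+2$
without multiple roots, then the smooth curve $z^{2g+2}=f(x,y)$ maps onto
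$w^2=f(x,y)$. So all hyperelliptic curves are obtained.
In this note we answer the following question.

\medskip
\noindent\emph{Is every curve defined over a number field dominated by a
smooth plane curve?}
\medskip

No bound is placed on the degree of the plane curve or of the map.
The dominated curves therefore form a countable union of constructible
subsets of $\cM_g$. A count of moduli, or any other argument about a very
general curve, cannot prevent this union from containing all algebraic
points. This does happen in other domination problems. By Belyi's theorem
\cite{belyi}, the countably many Galois covers of $\PP^1$ with three branch
points dominate all curves over $\overline{\QQ}$. The same difficulty is
familiar from the search for abelian varieties over $\overline{\QQ}$ which
are not isogenous to Jacobians (cf. \cite{tsimerman}).

We give an obstruction which can be tested on an individual curve.
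Let $\Lambda(C)$ be the supremum of $\lambda_1\cdot\mathrm{Area}$ over the
conformal metrics on $C$, where $\lambda_1$ is the first positive eigenvalue
of the Laplacian. Singular metrics are allowed
(cf. Definition \ref{deflambda}).

\begin{theorem}\label{main}
If a curve $C$ of genus $g\ge2$ is dominated by a smooth plane curve, then
\begin{equation}\label{maineq}
\Lambda(C)\le 16(1+\sqrt3)\,\pi\sqrt{g+1}.
\end{equation}
In particular, the hyperbolic metric of $C$ satisfies
$\lambda_1\le 11\sqrt{g+1}/(g-1)$.
\end{theorem}

Suppose that $C$ is itself a smooth plane curve. Then an estimate of this
order follows from the inequality
$\Lambda(C)\le 8\pi\,\mathrm{gon}(C)$ of Yang and Yau \cite{yangyau}.
Zograf \cite{zograf} and Abramovich \cite{abramovich} used that inequality
to bound the gonality of modular curves from below. Anni, Assaf and
Lorenzo Garc\'{\i}a \cite{aal} showed that only finitely many modular curves
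are isomorphic to smooth plane curves.
If $C$ is merely dominated by a plane curve of degree $d$, the evident
bound $\mathrm{gon}(C)\le d-1$ is of no use, since $d$ is arbitrary.
We replace the gonal pencil by a vector bundle on $C$, whose rank may be
arbitrarily large but whose slope is $O(\sqrt g)$. The use of maps to
projective spaces and to Grassmannians for estimating $\lambda_1$ is due to
Bourguignon, Li and Yau \cite{bly} and to Arezzo, Ghigi and Loi \cite{agl}.

The obstruction persists if the plane curve has a moderate number of
singularities, and also for complete intersections. For an integral curve
$X$, let $\delta(X)$ denote the difference between its arithmetic and
geometric genera.

\begin{theorem}\label{extensions}
Let $C$ be a curve of genus $g\ge3$.

1. If an integral plane curve $X$ of degree $d$, with arbitrary
singularities, dominates $C$, then
\begin{equation}\label{singeq}
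\delta(X)\ \ge\ \Bigl(\frac18-\frac{512\,\pi^2(g+1)}{\Lambda(C)^2}\Bigr)d^2 .
\end{equation}

2. If a smooth complete intersection curve in $\PP^n$ dominates $C$, then
\begin{equation}\label{cieq}
\Lambda(C)\le 8\pi\,(2n)^n\,(g+1)^{1-1/n}.
\end{equation}
\end{theorem}

By a \emph{modular curve} we mean the compactification of
$\Gamma\backslash\HH$, where $\Gamma$ is a congruence subgroup of
$PSL_2(\ZZ)$. Combined with known lower bounds for $\lambda_1$, the two
theorems give a negative answer to the question above.

\begin{corollary}\label{coromain}
1. No modular curve of genus $g>2110$ is dominated by a smooth plane curve.
Nor is the curve $X_0(N)$, which is defined over $\QQ$, for any
$N\ge 25320$.

2. An integral plane curve of degree $d$ which dominates a modular curve
of genus $g\ge23000$ has $\delta\ge d^2/10$.

3. For each $n$, only finitely many modular curves are dominated by smooth
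complete intersection curves in $\PP^n$.

4. Every curve of genus at least $2$ has a connected finite unramified
cover which is not dominated by a smooth plane curve.

5. There are subsets $U_g\subset\cM_g(\CC)$, open in the classical topology
and with Weil--Petersson probability tending to $1$ as $g\to\infty$, such
that no curve in $U_g$ is dominated by a smooth plane curve. In particular,
such curves exist over $\overline{\QQ}$ in every sufficiently large genus.
\end{corollary}

We also obtain explicit varieties over $\QQ$, of every dimension, which
are not birational to normal hypersurfaces (Example \ref{normal}).

The paper is arranged as follows. Section \ref{background} collects the
facts on eigenvalues and on maps to Grassmannians which we use.
In Section \ref{covers} we bound $\Lambda(C)$ in terms of a linear system
on an arbitrary cover of $C$. This shows that, when $\Lambda(C)$ is large,
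a map from a plane curve onto $C$ must have small degree.
In Section \ref{lifting} we show that a map of small degree would extend
to the plane. Section \ref{proofs} contains the proofs of the statements
above, together with examples. A known balancing lemma is proved in the
Appendix.

\section{Eigenvalues of conformal metrics on curves}\label{background}

\subsection{The conformal eigenvalue}

For a smooth real function $u$ on $C$, the Dirichlet integral
$\mathcal D(u)=\int_C du\wedge *du$ depends only on the complex structure.
We call a Borel measure $\mu$ on $C$ \emph{admissible} if it is positive,
finite, non-zero and has no atoms.

\begin{dfn}\label{deflambda}
For an admissible measure $\mu$ put
\[
\lambda_1(C,\mu)=\inf\Bigl\{\frac{\mathcal D(u)}{\int u^2\,d\mu}\ :\
u\in C^\infty(C,\RR),\ \int u\,d\mu=0,\ \int u^2\,d\mu>0\Bigr\},
\]
and let $\Lambda(C)=\sup_\mu\ \mu(C)\,\lambda_1(C,\mu)$.
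\end{dfn}

If $\mu$ is the area measure of a smooth conformal metric, then
$\lambda_1(C,\mu)$ is the usual first positive eigenvalue. We write
$\lambda_1(C)$ for its value for the hyperbolic metric, so that
\begin{equation}\label{hyp}
\Lambda(C)\ge4\pi(g-1)\lambda_1(C).
\end{equation}

\subsection{Curves with a spectral gap}

We shall use the following results.

\begin{theorem}\label{gaps}
1. (Kim--Sarnak \cite{kim}) If $\Gamma\subset PSL_2(\ZZ)$ is a congruence
subgroup, the spectrum of the Laplacian on the orthogonal complement of
the constants in $L^2(\Gamma\backslash\HH)$ lies in $[975/4096,\infty)$.

2. (Magee--Naud--Puder \cite{mnp}) Let $C$ be a closed hyperbolic surface
and let $\varepsilon>0$. With probability tending to $1$ as $m\to\infty$,
a random unramified cover of $C$ of degree $m$ has the same eigenvalues
in $[0,3/16-\varepsilon]$ as $C$, counted with multiplicity.

3. (Mirzakhani \cite{mirzakhani}) There is $c>0$ such that the
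Weil--Petersson probability of the set
$\{C\in\cM_g:\lambda_1(C)>c\}$ tends to $1$ as $g\to\infty$.
\end{theorem}

Let $C$ be the modular curve of a congruence subgroup $\Gamma$, and write
the index of $\Gamma$ in $PSL_2(\ZZ)$ as $12x$. The hyperbolic area of
$\Gamma\backslash\HH$ is an admissible measure on $C$ of total mass
$4\pi x$. A smooth function on $C$ restricts to a square integrable
function with finite Dirichlet integral on the complete orbifold
$\Gamma\backslash\HH$. Such a function lies in the form domain of the
Laplacian. Hence part 1 of Theorem \ref{gaps} and the Gauss--Bonnet
formula give
\begin{equation}\label{modular}
\Lambda(C)\ge\frac{975}{4096}\cdot4\pi x,\qquad g-1\le x .
\end{equation}

\subsection{Maps to Grassmannians}

Let $U$ be a complex vector space of dimension $w$, and let
$S\subset U\otimes\cO_C$ be a holomorphic subbundle of rank $r$, with
$0<r<w$. Given a Hermitian inner product on $U$, let $\Pi_p$ be the
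orthogonal projection of $U$ onto the fiber $S_p$. We regard $\Pi$ as a
smooth map from $C$ to the Euclidean space of Hermitian operators on $U$,
with norm $|A|^2=\tr A^2$. Its Dirichlet integral $\mathcal D(\Pi)$ is the
sum of those of its coordinates in an orthonormal basis.

\begin{lemma}\label{energy}
$\mathcal D(\Pi)=4\pi\deg S^*$.
\end{lemma}

\begin{proof}
Let $z=x+iy$ be a local coordinate centered at $p$. Near $p$, the fiber
$S_z$ is the graph of a linear map $Z(z):S_p\to S_p^\perp$, where $Z$ is
holomorphic in $z$ and $Z(0)=0$. Then
$\Pi_z=\Pi_p+Z(z)+Z(z)^*+O(|z|^2)$. So at $p$ we have
\[
|\partial_x\Pi|^2+|\partial_y\Pi|^2=4\tr\bigl(Z'(0)^*Z'(0)\bigr).
\]
The line bundle $\det S$ has a holomorphic frame of squared norm
$\det(1+Z^*Z)$. The Chern form of $\det S^*$ at $p$ is therefore
\[
\frac{i}{2\pi}\,\partial\bar\partial\log\det(1+Z^*Z)
=\frac1\pi\tr\bigl(Z'(0)^*Z'(0)\bigr)\,dx\wedge dy .
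\]
Comparing the two formulas and integrating over $C$ proves the claim.
\end{proof}

\begin{lemma}\label{balance}
Assume that for every subspace $0\ne U'\subsetneq U$ the inequality
\begin{equation}\label{stability}
\dim(S_p\cap U')<\frac rw\dim U'
\end{equation}
holds for all but finitely many $p\in C$. Then for every admissible
measure $\mu$ there is a Hermitian inner product on $U$ for which
\[
\int_C\Bigl(\Pi_p-\frac rw\Id\Bigr)d\mu(p)=0.
\]
\end{lemma}

This is a version of the theorem of Kempf and Ness \cite{kempfness}
(cf. also \cite{wang}). We prove it in the Appendix.

\section{Linear systems on covers and the first eigenvalue}\label{covers}

The main result of this section is Theorem \ref{transfer}. For $k=1$ and
$h=2$ it is the inequality of Yang and Yau. The last step of its proof is
the argument of \cite{agl}. The first two steps produce a bundle to which
that argument applies, with no stability assumption and no restriction on
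the ramification of the cover.

\begin{theorem}\label{transfer}
Let $\varphi:X\to C$ be a morphism of degree $k\ge1$ between smooth
connected projective curves. Let $L$ be a line bundle on $X$, and let
$V\subset H^0(X,L)$ be a subspace of dimension $h>k$. Then
\[
\Lambda(C)\le 4\pi\,\frac{h}{h-k}\cdot\frac{\deg L}{k}.
\]
In particular, if $h^0(X,L)\ge2k$ then $\Lambda(C)\le8\pi\deg L/k$.
\end{theorem}

\begin{proof}
\emph{Step 1. Choice of a subspace.}
For a non-zero subspace $W\subset V$, let $E_W$ be the image of the
evaluation map $W\otimes\cO_C\to\varphi_*L$. It is a locally free sheaf,
and its rank $r(W)$ satisfies $1\le r(W)\le k$.
Among the subspaces which minimize $r(W)/\dim W$, choose one of the least
dimension. Call it $W$, and put $E=E_W$, $r=r(W)$, $w=\dim W$. Then
\begin{equation}\label{choice}
\frac rw\le\frac kh<1,\qquad
r(W')>\frac rw\dim W'\quad\text{for } 0\ne W'\subsetneq W .
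\end{equation}

The dual of the surjection $W\otimes\cO_C\to E$ exhibits $S=E^*$ as a
subbundle of $U\otimes\cO_C$, where $U=W^*$. A subspace
$0\ne U'\subsetneq U$ is the annihilator of a subspace
$0\ne W'\subsetneq W$. For all but finitely many $p$, the map from $W'$ to
the fiber of $E$ at $p$ has rank $r(W')$. For these $p$,
\[
\dim(S_p\cap U')=r-r(W')<\frac rw\,(w-\dim W')=\frac rw\dim U' .
\]
So $S$ satisfies (\ref{stability}).

\emph{Step 2. The slope of $E$.} We claim that
\begin{equation}\label{slope}
\frac{\deg E}{r}\le\frac{\deg L}{k}.
\end{equation}
Let $\rho:Y\to C$ be the Galois closure of $\varphi$, and let $M$ be its
degree. Let $\sigma_1,\dots,\sigma_k:Y\to X$ be the morphisms with
$\varphi\circ\sigma_i=\rho$. Each of them has degree $M/k$. Pulling back
the evaluation map $\varphi^*\varphi_*L\to L$ by the $\sigma_i$, we obtain
a homomorphism
\[
\rho^*\varphi_*L\longrightarrow\bigoplus_{i=1}^k\sigma_i^*L .
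\]
It is an isomorphism at a general point $y$, since the points
$\sigma_i(y)$ make up the fiber of $\varphi$ over $\rho(y)$.
Hence there is a set $I$ of $r$ indices for which
$\rho^*E\to\bigoplus_{i\in I}\sigma_i^*L$ is generically an isomorphism.
Taking determinants gives $M\deg E\le r\,(M/k)\deg L$, which is
(\ref{slope}).

\emph{Step 3. Test functions.}
Let $\mu$ be an admissible measure, and choose an inner product on $U$
as in Lemma \ref{balance}. The coordinates of $\Pi-\frac rw\Id$ in an
orthonormal basis are smooth real functions $u$ with $\int u\,d\mu=0$.
Each of them satisfies $\lambda_1(C,\mu)\int u^2d\mu\le\mathcal D(u)$.
At every point of $C$ we have $|\Pi_p-\frac rw\Id|^2=r(1-r/w)$.
Summing over the coordinates and using Lemma \ref{energy}, we get
\[
\lambda_1(C,\mu)\,\mu(C)\;r\Bigl(1-\frac rw\Bigr)\le4\pi\deg E .
\]
The theorem now follows from (\ref{choice}) and (\ref{slope}).
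\end{proof}

Taking for $\varphi$ the identity and for $L$ a line bundle of degree
$g+1$, we recover the general bound
\begin{equation}\label{yy}
\Lambda(C)\le8\pi(g+1).
\end{equation}

\begin{corollary}\label{upper}
Let $X$ be an integral plane curve of degree $d$, whose normalization has
a morphism of degree $k$ onto a curve $C$ of genus $g\ge3$. Then
\[
\Lambda(C)\le\frac{16\pi d}{\sqrt k}.
\]
\end{corollary}

\begin{proof}
Let $e\ge0$ be the least integer with $\binom{e+2}2\ge2k$. Then
$e(e+1)<4k$, so $e<2\sqrt k$. The Riemann--Hurwitz formula gives
$4k\le k(2g-2)\le d(d-3)$, and hence $e<d$. Thus no non-zero form of
degree $e$ vanishes on $X$. The pull-back $L$ of $\cO(e)$ to the
normalization of $X$ therefore has $h^0(L)\ge2k$, and its degree is $ed$.
By Theorem \ref{transfer},
$\Lambda(C)\le8\pi ed/k\le16\pi d/\sqrt k$.
\end{proof}

\section{Lifting of morphisms to the ambient space}\label{lifting}

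In this section we bound the degree $k$ from below. It is a well known
principle that a morphism of small degree on a very positive divisor
extends to the ambient variety (cf. \cite{serrano}, \cite{lazarsfeld}).
We need only an elementary form of it.

Put $a=2g+2$. Fix a line bundle of degree $a$ on $C$ and a basis
$s_0,\dots,s_N$ of its space of sections. These sections embed $C$ in
$\PP^N$. By a theorem of Saint-Donat \cite{saintdonat}, valid in every
degree $\ge2g+2$, the image is an intersection of quadrics.

\begin{lemma}\label{lift}
Let $X\subset\PP^n$ be an integral curve with normalization
$\nu:\tilde X\to X$, and let $\ell$ be the colength in $\cO_X$ of the
conductor ideal. Let $\varphi:\tilde X\to C$ be a morphism of degree
$k\ge1$. Assume that every section of $\cO_X(e)$ is the restriction of a
form of degree $e$, and that
\[
h^0(X,\cO_X(e))>\ell+ka .
\]
Then there are forms $P_0,\dots,P_N$ of degree $e$ such that $P_0|_X\ne0$
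and
\begin{equation}\label{ratios}
P_i/P_0=\varphi^*(s_i/s_0)\quad\text{in }\CC(X).
\end{equation}
If $X$ is smooth, then $\dv(P_i|_X)=B+\varphi^*\dv(s_i)$ for all $i$,
where $B$ is an effective divisor of degree $e\deg X-ka$.
\end{lemma}

\begin{proof}
The conductor has the form $\nu_*\cO_{\tilde X}(-\mathfrak c)$ for an
effective divisor $\mathfrak c$ on $\tilde X$. The ideal
$\nu_*\cO_{\tilde X}(-\mathfrak c-\varphi^*\dv(s_0))\subset\cO_X$ has
colength $\ell+ka$. So its twist by $\cO(e)$ has a non-zero section $t$.
The products $t\cdot\varphi^*(s_i/s_0)$ are sections of
$\nu_*\cO_{\tilde X}(-\mathfrak c)\otimes\cO(e)\subset\cO_X(e)$. Let $P_i$
be forms which restrict to them. If $X$ is smooth, put
$B=\dv(t)-\varphi^*\dv(s_0)$.
\end{proof}

For a plane curve $X$ of degree $d$, all sections of $\cO_X(e)$ come from
forms, and $h^0(X,\cO_X(e))=\binom{e+2}2$ for $0\le e<d$. Moreover
$\ell=\delta(X)$, because $X$ is Gorenstein.

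\begin{prop}\label{lower}
Let $X$ be an integral plane curve of degree $d$, whose normalization has
a morphism of degree $k$ onto a curve $C$ of genus $g\ge2$.

1. One has $\delta(X)+k(2g+2)\ge d^2/8$.

2. If $X$ is smooth, then $d\le(1+\sqrt3)\sqrt{k(g+1)}$.
\end{prop}

\begin{proof}
Let $F=0$ be an equation of $X$. Suppose that an integer $e$ satisfies
\begin{equation}\label{conditione}
0\le e<d,\qquad \binom{e+2}2>\delta(X)+ka,
\end{equation}
and let $P=(P_0,\dots,P_N)$ be given by Lemma \ref{lift}.
If $q(P)=0$ for every quadratic form $q$ vanishing on $C$, then $P$
defines a non-constant rational map from $\PP^2$ to $C$. This is
impossible since $g>0$. So there is such a $q$ with $q(P)\ne0$.
By (\ref{ratios}) the form $q(P)$ vanishes on $X$. Hence
\begin{equation}\label{FG}
q(P)=FG,\qquad G\ne0,\qquad \deg G=2e-d .
\end{equation}

In particular $2e\ge d$. Therefore (\ref{conditione}) fails for
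$e=\lfloor(d-1)/2\rfloor$. For this $e$ we have $e+1\ge d/2$, and so
$\delta(X)+ka\ge\binom{e+2}2\ge d^2/8$. This proves 1.

Now let $X$ be smooth, and let $e\ge0$ be the least integer with
$\binom{e+2}2>ka$. Then $e\le\sqrt{2ka}$. We claim that
\begin{equation}\label{claim}
d(d-e)\le ka .
\end{equation}
We may assume that $e<d$, so that (\ref{conditione}) and (\ref{FG}) hold.
Since $\deg G<d$, the form $G$ does not vanish identically on $X$.
Let $x\in X$. Pass to an affine chart containing $x$, and choose a partial
derivative $\partial$ with $\partial F(x)\ne0$. Differentiating (\ref{FG})
and restricting to $X$ gives
\[
G\,\partial F=\sum_{i=0}^N q_i(P)\,\partial P_i\quad\text{on }X,
\]
where the linear forms $q_i$ are the partial derivatives of $q$.
Each $q_i(P)$ is a linear combination of $P_0,\dots,P_N$. So it vanishes
at $x$ to order at least the multiplicity of $x$ in the divisor $B$ of
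Lemma \ref{lift}. Thus $\dv(G|_X)\ge B$. Comparing degrees, we obtain
$(2e-d)d\ge ed-ka$, which is (\ref{claim}).

It follows that $d^2-d\sqrt{2ka}-ka\le0$. Hence
\[
d\le\frac{\sqrt2+\sqrt6}{2}\sqrt{ka}=(1+\sqrt3)\sqrt{k(g+1)}. \qedhere
\]
\end{proof}

\section{Proofs of the main theorems and examples}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
For $g=2$ the inequality (\ref{maineq}) follows from (\ref{yy}).
Let $g\ge3$, and let a smooth plane curve of degree $d$ map onto $C$ with
degree $k$. Corollary \ref{upper} and part 2 of Proposition \ref{lower}
give
\[
\Lambda(C)\le\frac{16\pi d}{\sqrt k}\le16(1+\sqrt3)\,\pi\sqrt{g+1}.
\]
The last assertion follows from (\ref{hyp}), since $4(1+\sqrt3)<11$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extensions}]
Let $k$ be the degree of the morphism onto $C$. In the situation of
part 1, Corollary \ref{upper} gives $k\le256\pi^2d^2/\Lambda(C)^2$.
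Substituting this in part 1 of Proposition \ref{lower} yields
(\ref{singeq}).

We prove part 2 by induction on $n$. For $n=1$ there is nothing to prove,
since $\PP^1$ does not dominate $C$. Let $n\ge2$, and let $X\subset\PP^n$
be a smooth curve dominating $C$, whose ideal is generated by forms
$F_1,\dots,F_{n-1}$ of degrees $d_1\le\dots\le d_{n-1}=d$. Put
$D=\deg X=\prod d_i$ and $h(e)=h^0(X,\cO_X(e))$.

The curve $X$ is connected and projectively normal, and
\[
\sum_{e\ge0}h(e)t^e=(1-t)^{-2}\prod_{i=1}^{n-1}(1+t+\dots+t^{d_i-1}).
\]
So $h(e)$ is the number of $n$-tuples $(b_1,\dots,b_n)$ of non-negative
integers with $\sum b_i\le e$ and with $b_i<d_i$ for $i<n$.
Let $m$ be an integer with $1\le m\le d$. Counting only the tuples with
all $b_i<m$, we find
\begin{equation}\label{hilbert}
h(e)\ \ge\ m\prod_{i=1}^{n-1}\min(m,d_i)\ \ge\ Dd\Bigl(\frac md\Bigr)^n
\qquad\text{for } e\ge n(m-1).
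\end{equation}
Put $e_0=\lfloor(d-1)/2\rfloor$. There are two cases.

\emph{Case 1: $h(e_0)>ka$.}
Let $Z$ be the surface $F_1=\dots=F_{n-2}=0$ (so $Z=\PP^2$ if $n=2$).
It is smooth along the smooth ample Cartier divisor $X$, and so has only
finitely many singular points. Being a connected complete intersection, it
is normal and irreducible.

Let $P$ be the forms of degree $e_0$ given by Lemma \ref{lift}. If a
quadratic form $q$ vanishes on $C$, then $q(P)$ lies in the ideal of $X$
and has degree less than $d$. Hence it lies in the ideal of $Z$.
Thus $P$ defines a non-constant rational map from $Z$ to $C$.
Two general points of $Z$ lie on a general hyperplane section, so this map
is non-constant on a general hyperplane section of $Z$. By Bertini's
theorem, that section is a smooth complete intersection curve in
$\PP^{n-1}$. The right hand side of (\ref{cieq}) increases with $n$, so we
conclude by induction.

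\emph{Case 2: $h(e_0)\le ka$.}
Put $v=Dd/k$. The integer $m=\lceil d/2n\rceil$ satisfies
$n(m-1)\le e_0$. So (\ref{hilbert}) gives $Dd\,(2n)^{-n}\le ka$, that is,
\begin{equation}\label{vbound}
v\le2\,(2n)^n(g+1).
\end{equation}

Assume first that $v\ge2$. Take $m=\lceil d\,(2/v)^{1/n}\rceil$ and
$e=n(m-1)$. Then $1\le m\le d$ and $e\le nd\,(2/v)^{1/n}$. Also
$h(e)\ge2k$ by (\ref{hilbert}). Theorem \ref{transfer} and (\ref{vbound})
give
\[
\Lambda(C)\le\frac{8\pi eD}{k}\le8\pi n\,2^{1/n}v^{1-1/n}
\le8\pi\,(2n)^n(g+1)^{1-1/n}.
\]

Assume now that $v<2$. By the Riemann--Hurwitz formula,
\[
k(2g-2)\le D\Bigl(\sum d_i-n-1\Bigr)<(n-1)Dd<2(n-1)k .
\]
So $g+1\le n$, and (\ref{cieq}) follows from (\ref{yy}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{coromain}]
Let $C$ be a modular curve of genus $g\ge2$ and of index $12x$. If $C$ is
dominated by a smooth plane curve, then (\ref{maineq}) and (\ref{modular})
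give
\[
x^2\le\Bigl(\frac{4096\cdot4(1+\sqrt3)}{975}\Bigr)^2(x+2)<2107.8\,(x+2).
\]
This forces $x<2110$. Hence the index is less than $25320$, and
$g\le2110$. The group $\Gamma_0(N)$ has index at least $N$, and $X_0(N)$
has genus at least $2$ for $N\ge50$. This proves 1.

By (\ref{modular}),
\[
\frac{512\,\pi^2(g+1)}{\Lambda(C)^2}\le\frac{565\,(g+1)}{(g-1)^2}.
\]
For $g\ge23000$ the right hand side is less than $1/40$, so 2 follows
from (\ref{singeq}).

If a modular curve with $g\ge3$ is dominated by a smooth complete
intersection in $\PP^n$, then (\ref{cieq}) and (\ref{modular}) bound
$x/(x+2)^{1-1/n}$ in terms of $n$. For $g\le2$, the number $x$ is bounded
by (\ref{yy}) and (\ref{modular}). The group $PSL_2(\ZZ)$ has only
finitely many subgroups of bounded index, and 3 follows.

By part 2 of Theorem \ref{gaps}, any curve $C$ of genus at least $2$ has
unramified covers $C'$ of arbitrarily large degree which are connected
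and have $\lambda_1(C')\ge\min(\lambda_1(C),1/8)$. For large degree they
violate the conclusion of Theorem \ref{main}. This proves 4.

Finally, let $U_g$ be the set of curves with
$\lambda_1(C)>11\sqrt{g+1}/(g-1)$. It is open, because $\lambda_1$ is
continuous on $\cM_g(\CC)$. Its probability tends to $1$ by part 3 of
Theorem \ref{gaps}. Algebraic points are dense in $\cM_g(\CC)$ in the
classical topology, and 5 follows.
\end{proof}

\begin{example}\label{normal}
Let $C=X_0(N)$ with $N\ge25320$, and let $Y$ be any variety which admits a
non-constant rational map to $C$. Then no normal hypersurface
$Z\subset\PP^{m+1}$ has a dominant rational map to $Y$. Indeed, the
singular locus of $Z$ has codimension at least two in $Z$. So a general
plane meets $Z$ in a smooth plane curve, and this curve would dominate
$C$. In particular, the $m$-dimensional variety $X_0(N)\times\PP^{m-1}$,
which is defined over $\QQ$, is not birational over $\CC$ to a normal
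hypersurface. For constructions of irregular normal surfaces in $\PP^3$
see \cite{clm}.
\end{example}

\begin{example}
Apply part 4 of Corollary \ref{coromain} to the Fermat quartic. Its
unramified covers are defined over number fields. So the class of curves
over $\overline{\QQ}$ dominated by smooth plane curves is not closed under
unramified covers, although it is evidently closed under taking images.
\end{example}

\begin{remark}
For large $g$, part 5 of Corollary \ref{coromain} shows that the dominated
curves are not dense in $\cM_g(\CC)$ in the classical topology. Our method
does not decide whether they are Zariski dense. We do not claim that the
numerical bounds in Corollary \ref{coromain} are optimal.
\end{remark}

\section{Appendix: Balanced inner products}

Lemma \ref{balance} is not new. We include a proof because we apply it to
measures which need not be smooth.

\begin{proof}[Proof of Lemma \ref{balance}]
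Fix any Hermitian inner product on $U$. Let $\xi_p\in\bigwedge^rU$ be a
unit vector spanning $\bigwedge^rS_p$, and consider the continuous function
\[
\Psi(\gamma)=\int_C\log\|\gamma\,\xi_p\|\,d\mu(p),\qquad\gamma\in SL(U).
\]
We first show that $\Psi$ attains its minimum.

Let $A\ne0$ be a Hermitian operator of trace zero, with distinct
eigenvalues $\alpha_1<\dots<\alpha_l$. Note that $l\ge2$. Let $U_j$ be the
sum of the first $j$ eigenspaces, and put $r_j=\dim(S_p\cap U_j)$ and
$r_0=0$. Choose a basis of $S_p$ adapted to the flag $S_p\cap U_j$.
For a basis vector $u\in U_j\setminus U_{j-1}$, the vector
$e^{-t\alpha_j}e^{tA}u$ converges, as $t\to\infty$, to the component of
$u$ in the $j$-th eigenspace. These limits are linearly independent. Hence
\[
\lim_{t\to\infty}\frac1t\log\|e^{tA}\xi_p\|
=\sum_{j=1}^l\alpha_j(r_j-r_{j-1})
=\alpha_l\,r-\sum_{j<l}(\alpha_{j+1}-\alpha_j)\,r_j .
\]
By (\ref{stability}), for all but finitely many $p$ this is greater than
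\[
\frac rw\Bigl(\alpha_l\,w-\sum_{j<l}(\alpha_{j+1}-\alpha_j)\dim U_j\Bigr)
=\frac rw\tr A=0 .
\]
The functions $t^{-1}\log\|e^{tA}\xi_p\|$ are uniformly bounded, and $\mu$
has no atoms. So $\Psi(e^{tA})>0$ for large $t$.

The function $t\mapsto\Psi(e^{tA})$ vanishes at $0$. It is convex, because
$\|e^{tA}\xi_p\|^2$ is a combination of real exponentials with
non-negative coefficients. So once it is positive at some $t_0>0$, it is
positive for all $t\ge t_0$. Since the sphere $|A|=1$ is compact, there is
$T$ such that $\Psi(e^A)>0$ for all Hermitian $A$ of trace zero with
$|A|\ge T$. Every element of $SL(U)$ has the form $\kappa e^A$, with
$\kappa$ unitary and $A$ Hermitian of trace zero, and
$\Psi(\kappa e^A)=\Psi(e^A)$. As $\Psi(\Id)=0$, it follows that $\Psi$
attains its minimum at some $\gamma_0$.

Let $\Pi'_p$ be the orthogonal projection onto $\gamma_0S_p$. For every
Hermitian $A$ of trace zero,
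\[
0=\frac{d}{dt}\Big|_{t=0}\Psi(e^{tA}\gamma_0)
=\int_C\tr(A\,\Pi'_p)\,d\mu(p).
\]
Thus $\int_C\Pi'_p\,d\mu$ is a scalar operator. Its trace is $r\mu(C)$, so
it equals $\frac rw\mu(C)\Id$. The inner product
$(u,u')\mapsto\langle\gamma_0u,\gamma_0u'\rangle$ therefore has the
required property.
\end{proof}

\end{document}
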